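\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\Jac}{\mathcal J}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Nematic flow at singular times]{H\"older continuity at singular times for\\ nematic liquid crystal flow in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that at a finite-time singularity of the Ericksen--Leslie system on the plane or a flat torus, the director has a H\"older continuous limit, no kinetic energy is lost, and the elastic energy drops by a multiple of $4\pi$. The same argument applies to the Landau--Lifshitz--Gilbert equation into any closed oriented surface.
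\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be the Euclidean plane or a flat two-dimensional torus. Let $N\subset\R^K$ be a smooth closed connected oriented surface, with area $A$ and complex structure $J$. For a map $d:M\to N$ we write
$$E(d)=\frac12\int_M|\na d|^2$$
for its energy and $\tau(d)$ for its tension, that is, the part of $\Delta d$ tangent to $N$. Lebesgue norms over the whole domain are denoted by $\norm{\cdot}_p$.

A planar flow of nematic liquid crystal consists of a velocity field $u$ on $M$ and a director $d$ with values in the unit sphere $N=S^2$. The pair solves the Ericksen--Leslie system
\begin{equation}\label{EL}
\begin{aligned}
\partial_tu+u\cdot\na u+\na p&=\Div\sigma-\Div(\na d\odot\na d),\qquad \Div u=0,\\
\partial_td+u\cdot\na d&=V,
\end{aligned}
\end{equation}
where $(\na d\odot\na d)_{ij}=\ip{\partial_id,\partial_jd}$. The \emph{simplified system} has $\sigma=\na u$ and $V=\tau(d)$, and couples the Navier--Stokes equations to the harmonic map flow. In the full system with one elastic constant, $\sigma$ and $V$ are linear in $(\na u,\tau(d))$, with coefficients depending on $d$. Setting
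$$\En=\tfrac12\norm u_2^2+E(d),\qquad D=\norm{\na u}_2^2+\norm{\tau(d)}_2^2,$$
we only require that, for some constant $\Lambda_0$,
\begin{equation}\label{structure}
\norm\sigma_2+\norm V_2\leq\Lambda_0\sqrt D,\qquad \int_M\big(\sigma:\na u+\ip{V,\tau(d)}\big)\geq\Lambda_0^{-1}D.
\end{equation}
This is clear for the simplified system. For the full system it holds under the usual conditions on the Leslie coefficients, see \cite{HLW}.

We call a solution \emph{smooth} on $[0,T)$ if $u$, $\na d$, $\partial_tu$ and $\partial_td$ are continuous from $[0,T)$ to $H^k(M)$ for every $k$. Smooth solutions can break down in finite time through the formation of harmonic spheres, or \emph{bubbles}, see \cite{LLWWZ} and Remark \ref{rmk:limits}. The global weak solutions of Lin--Lin--Wang \cite{LLW}, Hong \cite{Hong} and Huang--Lin--Wang \cite{HLW} are obtained by restarting at such a time $T$ from the weak limit $(u_T,d_T)$. Their theory gives $u_T,\na d_T\in L^2$, which just fails to make $d_T$ continuous. To our knowledge it has remained open whether a singularity can leave a discontinuity in the director. We show that it cannot, whatever the number and arrangement of the bubbles.

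\begin{thm}\label{thm:main} (Main theorem.)
Let $(u,d)$ be a smooth solution of \eqref{EL} and \eqref{structure} on $M\times[0,T)$, with $T<\infty$, and let $(u_T,d_T)$ be its weak limit as $t\uparrow T$. Then there is $\alpha\in(0,1)$, depending only on $M$, $\Lambda_0$ and an upper bound for $\En(0)$, for which the following hold.
\begin{enumerate}
\item[(i)] Both $u_T$ and $\na d_T$ lie in $H^\alpha(M)$. In particular, $d_T$ is H\"older continuous with exponent $\alpha$.
\item[(ii)] We have $u(t)\to u_T$ strongly in $L^2(M)$, and there is an integer $n\geq0$ with
$$\lim_{t\uparrow T}E(d(t))=E(d_T)+4\pi n.$$
\item[(iii)] There is a constant $C$, depending on the solution, such that for all $t<T$
$$\int_t^TD\,dt'\leq C(T-t)^\alpha,\qquad \norm{d(t)-d_T}_2\leq C(T-t)^{\frac{1+\alpha}2}.$$
\end{enumerate}
\end{thm}

\begin{rmk}
Suppose that $t_k\uparrow T$, $\lambda_k\to0$, and that $d(x_k+\lambda_k\,\cdot,t_k)$ converges in $L^2_{loc}$ to a nonconstant map. Since $d_T$ is uniformly continuous, $\norm{d(t_k)-d_T}_2$ is at least a fixed multiple of $\lambda_k$ for large $k$. By (iii), every bubble therefore forms at a scale $O((T-t)^{(1+\alpha)/2})$, which beats the parabolic scale by a power. Compare the notion of strict type-II blow-up in \cite{W-strict}.
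\end{rmk}

\begin{rmk}\label{rmk:limits}
For a corotational map, $\Div(\na d\odot\na d)$ is a gradient. Hence the singular harmonic map flows of Rapha\"el and Schweyer \cite{RS} solve the simplified system on $\R^2$ with $u=0$. Their bubble has scale comparable to $(T-t)/|\log(T-t)|^2$, so (iii) fails for $\alpha>1$. We do not determine the best exponent, and we do not treat domains with boundary. We also do not prove that the positions of the bubbles, which are carried by the fluid, converge as $t\uparrow T$.
\end{rmk}

The question of continuity originates with the harmonic map flow. Topping \cite{T-winding} constructed a flow into a smooth four-dimensional target whose limit at the singular time is discontinuous, and conjectured that real-analytic targets do not allow this. Continuity is known when the energy is H\"older continuous in time \cite{T-holder}, and for almost holomorphic flows into suitable K\"ahler manifolds \cite{SW,HLS}. Waldron \cite{W-weighted} proved it for flows from the plane into the round two-sphere, and Rupflin, Waldron and Woodward \cite{RWW} proved it for analytic targets when the bubbles are isolated. The last two works use \L ojasiewicz inequalities with weights, and Waldron's is tied to Struwe's monotonicity formula. We know of no such formula for \eqref{EL}. Even the local energy identity is problematic there, since it contains a flux $\int|\na d|^2\,u\cdot\na\varphi$ that $\En$ and $D$ do not control.

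Our proof uses neither, and for this reason it also covers the Landau--Lifshitz--Gilbert equation
\begin{equation}\label{LLG}
\partial_td=c_1\tau(d)+c_2J\tau(d)+f,\qquad c_1>0,\quad c_2\in\R.
\end{equation}
Here $f$ is any tangent field with $\norm f_2\leq c_3(1+\norm{\na d}_2)$. On a torus this allows for anisotropy, bounded applied fields and the Dzyaloshinskii--Moriya interaction.

\begin{thm}\label{thm:LLG}
Let $N$ be any closed connected oriented surface with a smooth metric, and let $d$ be a smooth solution of \eqref{LLG} on $M\times[0,T)$, with $T<\infty$. Then (i)--(iii) hold for some $\alpha\in(0,1)$, with $u\equiv0$ and with $A$ in place of $4\pi$.
\end{thm}

Singular solutions of \eqref{LLG} with $c_2\neq0$ are constructed in \cite{WZZ}. For $c_2\ne0$, the only earlier continuity result we know of is that of Li and Song for almost holomorphic flows into $S^2$, described in \cite[\S1.1]{HLS}. For $c_2=0$ and $f=0$, Theorem \ref{thm:LLG} shows that a two-dimensional target needs neither analyticity nor a curvature condition.

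Behind both theorems lies the following scale-invariant estimate, which involves no evolution equation.

\begin{prop}\label{prop:quant}
For every $E_0<\infty$ there is $C<\infty$, depending only on $E_0$ and $N$, with the following property. If $v:\R^2\to N$ is smooth, equals a constant $q$ outside a compact set, and has $E(v)\leq E_0$, then
\begin{equation}\label{quant}
\dist\big(E(v),A\Z\big)\leq C\,\norm{\tau(v)}_2\,\norm{v-q}_2.
\end{equation}
\end{prop}

Quantisation estimates for maps into the round sphere were introduced by Topping \cite{T-annals}, who used the Hopf differential to keep the holomorphic and antiholomorphic parts of a map apart. The closest result to \eqref{quant} is Waldron's inequality $\dist(E(v),4\pi\Z)\leq C\norm{\tau(v)}_2$ for maps between round spheres, together with its local refinements \cite{W-Loj}. What matters for us is the factor $\norm{v-q}_2$. It measures the size of the bubbles without reference to their positions, and $L^2$ distances are unchanged by incompressible transport.

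The proof of Proposition \ref{prop:quant} uses a weighted estimate that resembles the uniform Poincar\'e estimate of Rupflin and Topping \cite{RT}. They use the Cauchy formula to bound a quadratic differential in $L^1$ by its antiholomorphic derivative, with a constant that is unaffected by long collars. The one obstruction is a Fourier mode that does not decay along the collar, and they remove it by an orthogonality relation. Like them, we use the Cauchy formula, applying it to the Hopf differential of $v$, and the neck between the bubbles and the constant $q$ is analogous to the collar. Here the neck is neutralised by the weight $|v-q|^2$, which is small along it (Lemma \ref{lemma:poincare}). A vector field on the target and a degree argument then show that this weighted norm is all that is needed.

To pass to the flow, we compare $d(t)$ with the part of $d_T$ at frequencies below $(T-t)^{-1/2}$. The difference of their energies is quantised up to an error that comes essentially from a single dyadic scale (Lemma \ref{lemma:relative}). On the other hand, this difference contains all the energy that is still to be dissipated, as well as the high-frequency energy of the limit. The tail of a convergent series is thus bounded by its nearby terms, which forces geometric decay. This last step is a form of Widman's hole-filling \cite{Wid}, organised with the help of Tao's frequency envelopes \cite{Tao}.

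\section{Proof of the main result}

Only three properties of the equations will be used, and we begin by isolating them. Throughout we write $g=1+\sqrt D$.

\textit{Assumptions:}
The pair $(u,d)$ is smooth on $M\times[0,T)$, with $T<\infty$, the map $d$ takes values in $N$, and $\Div u=0$. There is a constant $\Lambda$ such that at every time
\begin{gather}
\En\leq\Lambda,\qquad \frac{d\En}{dt}\leq\Lambda-\Lambda^{-1}g^2,\label{A1}\\
\norm{\partial_td+u\cdot\na d}_2\leq\Lambda g,\label{A2}\\
\Big|\int_M\partial_tu\cdot\xi\Big|\leq\Lambda g\,\big(\norm{\na\xi}_2+\norm\xi_\infty\big)\quad\text{for all divergence-free }\xi\in H^2.\label{A3}
\end{gather}

Let us check these for \eqref{EL}. Up to a gradient, $\Div(\na d\odot\na d)$ equals $\ip{\tau(d),\na d}$. For divergence-free $\xi$ we therefore have
$$\int_M\partial_tu\cdot\xi=\int_M(u\otimes u-\sigma):\na\xi-\int_M\ip{\tau(d),\xi\cdot\na d}.$$
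Taking $\xi=u$ and adding $\frac d{dt}E(d)=-\int\ip{\tau(d),V-u\cdot\na d}$ gives $\En'\leq-\Lambda_0^{-1}D$, and hence \eqref{A1}. The bound \eqref{A2} is contained in \eqref{structure}. The bound \eqref{A3} follows from the displayed formula, \eqref{structure} and Ladyzhenskaya's inequality $\norm u_4^2\leq C\norm u_2\norm u_{H^1}$. The resulting $\Lambda$ depends only on $M$, $\Lambda_0$ and an upper bound for $\En(0)$.

For \eqref{LLG} we take $u=0$. Then $E'\leq-\frac{c_1}2D+C(1+E)$, so $E$ is bounded on $[0,T)$ by Gronwall's inequality, and \eqref{A1}--\eqref{A3} follow. It is therefore enough to deduce (i)--(iii), with $A$ in place of $4\pi$, from the assumptions. Unless stated otherwise, $C$ denotes a constant depending only on $M$, $N$ and $\Lambda$.

By \eqref{A1}, the function $g^2$ is integrable on $(0,T)$, and $\En(t)$ has a limit $\En_*$ as $t\uparrow T$. The solution itself has a limit as well.

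\begin{lemma}\label{lemma:limits}
Under the above assumptions, $u(t)$ and $d(t)-d(0)$ converge strongly in $L^2(M)$ as $t\uparrow T$.
\end{lemma}

We denote the limits by $u_T$ and $d_T-d(0)$. Then $\na d(t)$ converges weakly in $L^2$ to $\na d_T$, so that
$$\En_T:=\tfrac12\norm{u_T}_2^2+E(d_T)\leq\En_*.$$

The central step is the following version of Proposition \ref{prop:quant}. The constant $q$ is replaced by a slowly varying map, which need not take values in $N$.

\begin{lemma}\label{lemma:relative}
For every $E_0<\infty$ there are $r_0>0$ and $C<\infty$, depending only on $E_0$, $M$ and $N$, such that the following holds. Let $d:M\to N$ and $\bar d:M\to\R^K$ be smooth, with $\na d,\na\bar d\in H^1$ and $E(d),E(\bar d)\leq E_0$. For $0<r\leq r_0$ set
$$\eps=r\norm{\tau(d)}_2+r^{-1}\norm{d-\bar d}_2+r\norm{\na\bar d}_\infty+r\norm{\Delta\bar d}_2.$$
Then
$$\dist\big(E(d)-E(\bar d),A\Z\big)\leq C\eps^2.$$
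\end{lemma}

We will combine this with an elementary fact about series.

\begin{lemma}\label{lemma:series}
For every $C_1<\infty$ there is $\beta\in(0,\frac12]$ with the following property. If $(a_i)_{i\geq0}$ is nonnegative and summable, and
\begin{equation}\label{tail}
\sum_{i>j}a_i\leq C_1\sum_{i\geq0}2^{-|i-j|}a_i\qquad\text{for all sufficiently large }j,
\end{equation}
then $\sum_i2^{\beta i}a_i<\infty$.
\end{lemma}

We first explain how these three lemmas imply the theorems. For $j\geq0$, let $P_j$ be the $L^2$-orthogonal projection onto Fourier frequencies of length at most $2^j$. Set $Q_0=P_0$ and $Q_i=P_i-P_{i-1}$ for $i\geq1$. These operators commute with derivatives and satisfy Bernstein's inequalities
\begin{equation}\label{bernstein}
\norm{P_jh}_\infty+\norm{\na P_jh}_2\leq C2^j\norm h_2,\qquad\norm{(1-P_j)h}_2\leq2^{-j}\norm{\na h}_2.
\end{equation}
Testing \eqref{A3} with $\xi=P_j(u(t)-u(s))$ gives
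\begin{equation}\label{lowfreq}
\norm{P_j(u(t)-u(s))}_2\leq C2^j\int_s^tg\qquad\text{for }0\leq s<t<T.
\end{equation}

With $I_i=(T-4^{-i},T-4^{-i-1})\cap(0,T)$, we define
$$a_i=\norm{Q_iu_T}_2^2+\norm{Q_i\na d_T}_2^2+\int_{I_i}g^2,\qquad y_j=\sum_{i\geq0}2^{-|i-j|}a_i^{1/2}.$$
The sequence $(a_i)$ is summable, so $y_j\to0$. By Cauchy--Schwarz,
\begin{equation}\label{envelope}
y_j^2\leq3\sum_{i\geq0}2^{-|i-j|}a_i.
\end{equation}

Fix $j$ so large that $r=2^{-j}\leq\min(r_0,\sqrt T)$, where $r_0$ comes from Lemma \ref{lemma:relative} with $E_0=\Lambda$. Let $\bar u=P_ju_T$, and let $\bar d$ be obtained from $d_T$ by removing the frequencies above $2^j$. Thus $\na\bar d=P_j\na d_T$, and $d_T-\bar d$ is an $L^2$ function containing only frequencies above $2^j$. Applying \eqref{bernstein} to each dyadic piece, we find
\begin{equation}\label{reference}
r^{-1}\norm{d_T-\bar d}_2+r\big(\norm{\na\bar d}_\infty+\norm{\Delta\bar d}_2+\norm{\bar u}_\infty+\norm{\na\bar u}_2\big)\leq Cy_j.
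\end{equation}
Since $|I_i|\leq4^{-i}$, Cauchy--Schwarz on each $I_i$ gives
\begin{equation}\label{gint}
r^{-1}\int_{T-r^2}^Tg\leq\sum_{i\geq j}2^{j-i}a_i^{1/2}\leq y_j.
\end{equation}
Since $|I_j|=\frac34r^2$ and $g\geq1$, we can also pick a time $t_j\in I_j$ with
\begin{equation}\label{goodtime}
r\leq r\,g(t_j)\leq2y_j.
\end{equation}

We now compare the solution at time $t_j$ with $(\bar u,\bar d)$, starting with the director. As $u$ is divergence-free,
$$\frac12\frac d{dt}\norm{d-\bar d}_2^2=\int_M\ip{d-\bar d,\ \partial_td+u\cdot\na d-u\cdot\na\bar d}.$$
By \eqref{A1} and \eqref{A2}, the function $\norm{d(t)-\bar d}_2$ therefore changes at a rate of at most $C(g+\norm{\na\bar d}_\infty)$. Integrating back from time $T$ and using \eqref{reference} and \eqref{gint}, we obtain
\begin{equation}\label{dclose}
\norm{d(t)-\bar d}_2\leq Cr\,y_j\qquad\text{for all }t\in[T-r^2,T).
\end{equation}
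In view of \eqref{reference}, \eqref{goodtime} and \eqref{dclose}, Lemma \ref{lemma:relative} applies to $d(t_j)$ and $\bar d$ with $\eps\leq Cy_j$. Hence
\begin{equation}\label{elastic}
\dist\big(E(d(t_j))-E(\bar d),A\Z\big)\leq Cy_j^2.
\end{equation}

For the velocity, set $z=P_j(u(t_j)-u_T)$, so that
$$\norm{u(t_j)}_2^2-\norm{\bar u}_2^2=\norm{(1-P_j)u(t_j)}_2^2+\norm z_2^2+2\int_M(u(t_j)-u_T)\cdot\bar u.$$
The first term on the right is at most $Cy_j^2$ by \eqref{bernstein} and \eqref{goodtime}. The second is at most $Cy_j^2$ by \eqref{lowfreq} and \eqref{gint}. The third has absolute value at most $Cy_j^2$ by \eqref{A3} with $\xi=\bar u$, together with \eqref{reference} and \eqref{gint}. Combining this with \eqref{elastic}, we see that
$$q_j:=\En(t_j)-\tfrac12\norm{\bar u}_2^2-E(\bar d)\qquad\text{satisfies}\qquad\dist(q_j,A\Z)\leq Cy_j^2.$$

By orthogonality of the dyadic pieces,
\begin{equation}\label{qj}
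q_j-(\En_*-\En_T)=\En(t_j)-\En_*+\frac12\sum_{i>j}\big(\norm{Q_iu_T}_2^2+\norm{Q_i\na d_T}_2^2\big).
\end{equation}
The right-hand side tends to zero as $j\to\infty$. It follows that $\En_*-\En_T=nA$ for an integer $n\geq0$, and with Lemma \ref{lemma:limits} this proves (ii).

For large $j$, the point of $A\Z$ nearest to $q_j$ is $nA$, so the right-hand side of \eqref{qj} is at most $Cy_j^2$. Meanwhile \eqref{A1} and \eqref{goodtime} give
$$\En(t_j)-\En_*\geq\Lambda^{-1}\sum_{i>j}\int_{I_i}g^2-\Lambda r^2\geq\Lambda^{-1}\sum_{i>j}\int_{I_i}g^2-Cy_j^2.$$
Thus $\sum_{i>j}a_i\leq Cy_j^2$ for all large $j$. By \eqref{envelope} this is \eqref{tail}, with $C_1$ depending only on $M$, $N$ and $\Lambda$. Lemma \ref{lemma:series} now yields
$$\sum_{i\geq0}4^{\alpha i}a_i<\infty,\qquad\alpha=\beta/2.$$
This says that $u_T,\na d_T\in H^\alpha$. Since $H^\alpha\subset L^{2/(1-\alpha)}$, Morrey's inequality completes the proof of (i). It also gives $\int_{T-4^{-j}}^Tg^2=O(4^{-\alpha j})$ and $y_j=O(2^{-\alpha j})$. By \eqref{reference} and \eqref{dclose}, these imply (iii). Theorems \ref{thm:main} and \ref{thm:LLG} are thereby reduced to the three lemmas, of which we treat the two simpler ones first.

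\begin{proof}[Proof of Lemma \ref{lemma:limits}]
Fix $s<T$. For $t>s$, incompressibility and \eqref{A2} give
$$\frac12\frac d{dt}\norm{d(t)-d(s)}_2^2\leq\Lambda g\norm{d(t)-d(s)}_2+\int_M|d(t)-d(s)|\,|u(t)|\,|\na d(s)|.$$
The last integral is at most $C$, because $N$ is bounded. Hence
$$\norm{d(t)-d(s)}_2\leq C\int_s^tg+C\sqrt{t-s},$$
and the claim for $d$ follows.

By \eqref{lowfreq}, each $P_ju(t)$ converges as $t\uparrow T$. It remains to show that the high frequencies are uniformly small. Let $i\geq1$ and $t\geq4^{-i}$. For $s\in(t-4^{-i},t)$, estimates \eqref{bernstein} and \eqref{lowfreq} give
$$\norm{Q_iu(t)}_2\leq2^{1-i}g(s)+C2^i\int_s^tg.$$
Averaging over $s$ and splitting the time interval dyadically, we get
$$\norm{Q_iu(t)}_2\leq C2^i\int_{t-4^{-i}}^tg\leq C\sum_{k\geq i}2^{i-k}\Big(\int_{t-4^{-k}}^{t-4^{-k-1}}g^2\Big)^{1/2}.$$
Young's inequality for sequences then shows that
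$$\norm{(1-P_j)u(t)}_2^2\leq C\int_{t-4^{-j}}^tg^2\qquad\text{whenever }t\geq4^{-j}.$$
As $g^2$ is integrable, this tends to zero as $j\to\infty$, uniformly for $t\in[T/2,T)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:series}]
Suppose that \eqref{tail} holds for $j\geq j_1$. For $L>j_1$ and $\beta\in(0,\frac12]$, set
$$S_L=\sum_{i\geq0}2^{\beta\min(i,L)}a_i<\infty.$$
Multiply \eqref{tail} by $2^{\beta j}$ and sum over $j_1\leq j<L$. The left-hand side becomes
$$\sum_{i>j_1}\frac{2^{\beta\min(i,L)}-2^{\beta j_1}}{2^\beta-1}\,a_i\ \geq\ \frac{S_L-2^{\beta j_1}\sum_ia_i}{2^\beta-1}.$$
For $j<L$ we have $j\leq\min(i,L)+|i-j|$. The right-hand side is therefore at most $C_1S_L\sum_{k\in\Z}2^{-|k|/2}\leq6C_1S_L$. If we choose $\beta$ with $6C_1(2^\beta-1)\leq\frac12$, then $S_L\leq2^{1+\beta j_1}\sum_ia_i$ for every $L$.
\end{proof}

Next we reduce Lemma \ref{lemma:relative} to Proposition \ref{prop:quant}. We use the $\eps$-regularity estimate of Ding and Tian \cite[Lemma 2.1]{DT}. It provides $\eps_0>0$ and $C<\infty$, depending only on $N$, such that every smooth map $d$ from a unit disc $B_1(x)$ to $N$ with energy $E(d;B_1(x))\leq\eps_0$ satisfies
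\begin{equation}\label{epsreg}
\norm{\na^2d}_{L^2(B_{1/2}(x))}\leq C\big(\norm{\na d}_{L^2(B_1(x))}+\norm{\tau(d)}_{L^2(B_1(x))}\big).
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma:relative}]
In this proof the constants depend only on $E_0$ and $N$. After dilating $M$ we may assume that $r=1$. If $M$ is a torus, its injectivity radius is then as large as we wish, provided that $r_0$ is small. We may also assume that $\eps$ is smaller than any given constant, since the distance to $A\Z$ never exceeds $A$. Write $w=d-\bar d$.

Call $x$ \emph{bad} if $E(d;B_1(x))>\eps_0$, and \emph{good} otherwise. Take a maximal set of bad points $x_l$ with mutual distances at least $2$. It has at most $E_0/\eps_0$ elements, and with $R=2$ the discs $B_R(x_l)$ cover all bad points. Whenever two centres are less than $16R$ apart, we discard one of them and replace $R$ by $17R$. This process ends with a radius $2\leq R\leq C$ for which the discs $B_R(x_l)$ cover the bad points and the discs $B_{8R}(x_l)$ are disjoint.

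At a good point $x$, estimate \eqref{epsreg} and the bound on $\na\bar d$ control the $C^{0,1/2}$ seminorm of $w$ on $B_{1/2}(x)$ by a constant. Since $\norm w_2\leq\eps$, this gives $|w(x)|\leq C\eps^{1/3}$. Choose a cut-off function $\varphi$ that vanishes on the discs $B_R(x_l)$, equals one outside the discs $B_{2R}(x_l)$, and has $|\na\varphi|\leq1$. We have
$$|\Delta w|\leq|\tau(d)|+|\Delta\bar d|+C|\na\bar d|^2+C|\na w|^2,$$
and each of the first three terms has $L^2$ norm at most $C\eps$. Integrating $\ip{\Delta w,\varphi^2w}$ by parts gives
$$\int\varphi^2|\na w|^2\leq2\int\varphi|w||\na w|+C\eps^2+C\eps^{1/3}\int\varphi^2|\na w|^2.$$
For small $\eps$ we conclude that $\int\varphi^2|\na w|^2\leq C\eps^2$. In particular,
\begin{equation}\label{annulus}
E\big(d;B_{8R}(x_l)\setminus B_{2R}(x_l)\big)\leq C\eps^2\qquad\text{for each }l.
\end{equation}

Now take a cut-off function $\psi$ with values in $[0,1]$ that vanishes on the discs $B_{2R}(x_l)$, equals one outside the discs $B_{4R}(x_l)$, and has $|\na\psi|\leq1$. Then
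$$\int\psi\big(|\na d|^2-|\na\bar d|^2\big)=\int\psi|\na w|^2-2\int\ip{w,\psi\Delta\bar d+\na\psi\cdot\na\bar d}=O(\eps^2).$$
The discs $B_{4R}(x_l)$ have bounded total area, so the energy of $\bar d$ on them is $O(\eps^2)$. Together with \eqref{annulus}, this shows that
\begin{equation}\label{localise}
E(d)-E(\bar d)=\sum_lE\big(d;B_{4R}(x_l)\big)+O(\eps^2).
\end{equation}

Fix $l$, take $x_l$ as the origin, and let $q$ be a value of $d$ on the annulus $\mathcal R=B_{6R}\setminus B_{4R}$. All points of $\mathcal R$ are good. Thus \eqref{epsreg}, \eqref{annulus} and the Poincar\'e and Sobolev inequalities give
$$\norm{d-q}_{L^\infty(\mathcal R)}+\norm{d-q}_{W^{2,2}(\mathcal R)}\leq C\eps.$$
Hence $\norm{\bar d-q}_{L^2(\mathcal R)}\leq C\eps$. Since $|\na\bar d|\leq\eps$, it follows that $|\bar d-q|\leq C\eps$ on $B_{6R}$, and so $\norm{d-q}_{L^2(B_{6R})}\leq C\eps$.

Let $\Pi$ be the nearest point projection onto $N$, and let $\zeta\in C_c^\infty(B_{6R})$ be a standard cut-off function equal to one on $B_{5R}$. The map $v=\Pi(q+\zeta(d-q))$, extended by $q$, is smooth on $\R^2$ and agrees with $d$ on $B_{4R}$. It also satisfies $\norm{v-q}_{W^{2,2}(\mathcal R)}\leq C\eps$. Consequently
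$$\norm{\tau(v)}_2+\norm{v-q}_2\leq C\eps,\qquad E(v)=E(d;B_{4R})+O(\eps^2).$$
By Proposition \ref{prop:quant}, each of the boundedly many summands in \eqref{localise} lies within $C\eps^2$ of $A\Z$.
\end{proof}

We are left with Proposition \ref{prop:quant}, and from now on constants depend only on $E_0$ and $N$. Given $v$ as in the proposition, we write $\tau=\tau(v)$ and
$$v_\pm=\tfrac12(\partial_1v\mp J\partial_2v),\qquad\text{so that}\qquad\partial_1v=v_++v_-,\quad\partial_2v=J(v_+-v_-).$$
Let $e=\frac12|\na v|^2$ be the energy density and $\Jac=\ip{J\partial_1v,\partial_2v}$ the Jacobian. The Hopf differential of $v$ is $\phi\,dz^2$, where $\phi=|\partial_1v|^2-|\partial_2v|^2-2i\ip{\partial_1v,\partial_2v}$. Direct computation gives
\begin{equation}\label{algebra}
e=|v_+|^2+|v_-|^2,\qquad\Jac=|v_+|^2-|v_-|^2,\qquad|\phi|=4|v_+||v_-|,
\end{equation}
as well as
\begin{equation}\label{dbar}
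\partial_{\bar z}\phi=\ip{\tau,\partial_1v}-i\ip{\tau,\partial_2v}.
\end{equation}

The proof has two analytic ingredients. The first is the weighted Poincar\'e estimate announced in the introduction. Its constant does not involve the size of the support of the differential.

\begin{lemma}\label{lemma:poincare}
Let $\psi\,dz^2$ be a smooth compactly supported quadratic differential on $\C$, and let $m\in L^1\cap L^\infty$ be nonnegative. Then
$$\int_\C m|\psi|\leq2\,\norm m_\infty^{1/2}\norm m_1^{1/2}\,\norm{\partial_{\bar z}\psi}_1.$$
\end{lemma}

The second allows us to separate the region where $v$ is essentially holomorphic from the rest by a curve with short image. It is a regularised form of the Bochner formula for harmonic maps between surfaces \cite{SY}.

\begin{lemma}\label{lemma:bochner}
Let $v$ be as in Proposition \ref{prop:quant}, with $\norm\tau_2\leq1$, and set
$$\omega=\log(1+|v_+|^2)-\log(1+|v_-|^2).$$
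Then $\int_{\{0<\omega<1\}}|\na\omega|^2\leq C$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:quant}]
Replacing $v$ by $v(\lambda\,\cdot)$ preserves the energy, multiplies $\norm\tau_2$ by $\lambda$ and divides $\norm{v-q}_2$ by $\lambda$. It therefore suffices to prove that
$$\dist(E(v),A\Z)\leq C\kappa,\qquad\kappa:=\norm{v-q}_2,$$
when $\norm\tau_2\leq1$. We may also suppose that $\kappa\leq1$. By \eqref{dbar} we have $\norm{\partial_{\bar z}\phi}_1\leq\sqrt{2E_0}$, so Lemma \ref{lemma:poincare} with $m=|v-q|^2$ gives
\begin{equation}\label{hopf}
\int|v-q|^2|\phi|\leq C\kappa.
\end{equation}

Our first aim is to discard the region where $v$ is close to $q$. Let $3\rho$ be the injectivity radius of $N$. In normal coordinates $x$ centred at $q$, the area form is $\theta(x)\,dx$ with $\theta=1+O(|x|^2)$. The vector field
$$X(x)=\frac x{\theta(x)}\int_0^1s\,\theta(sx)\,ds$$
has $\Div X=\theta(x)^{-1}\int_0^1\frac d{ds}\big(s^2\theta(sx)\big)ds=1$. Moreover $X=\frac12x+O(|x|^3)$ and $\na X=\frac12\mathrm{Id}+O(|x|^2)$. We cut $X$ off between the geodesic radii $\rho$ and $2\rho$, and extend it by zero. Writing $B$ for the trace-free symmetric part of $\na X$, we then have
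$$|X(p)|\leq C|p-q|,\qquad|B(p)|\leq C|p-q|^2\qquad\text{for all }p\in N.$$
The function $\chi=1-\Div X$ satisfies $|\chi|\leq C$ and $\int_N\chi=A$. It vanishes outside $U$, the complement in $N$ of the closed geodesic disc of radius $\rho$ about $q$.

Since $B$ is trace-free and $N$ is two-dimensional, $B(J\xi,J\xi)=-B(\xi,\xi)$. Hence $\sum_iB(\partial_iv,\partial_iv)=4B(v_+,v_-)$, and integration by parts gives
$$-\int\ip{\tau,X(v)}=\int\sum_i\ip{\na_{\partial_iv}X,\partial_iv}=\int(1-\chi(v))\,e+4\int B(v_+,v_-).$$
The left-hand side is $O(\kappa)$ by Cauchy--Schwarz, and the last term is $O(\kappa)$ by \eqref{algebra} and \eqref{hopf}. Also $\int\chi(v)\Jac=A\deg v$, since $v$ extends smoothly to the sphere. Using $e=2|v_+|^2-\Jac$, we arrive at
\begin{equation}\label{reduced}
E(v)=2\int\chi(v)|v_+|^2-A\deg v+O(\kappa).
\end{equation}

It remains to show that the integral in \eqref{reduced} is close to $A\Z$. On the set $G=v^{-1}(U)$ we have $|v-q|\geq C^{-1}$, so \eqref{hopf} gives
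\begin{equation}\label{onG}
\int_G(1+|\phi|)\leq C(\kappa^2+\kappa)\leq C\kappa.
\end{equation}
Let $\omega$ be as in Lemma \ref{lemma:bochner}. We claim that
\begin{equation}\label{pointwise}
|v_-|^2\leq|\phi|\ \text{ where }\omega\geq0,\qquad|v_+|^2\leq C(1+|\phi|)\ \text{ where }\omega\leq1.
\end{equation}
The first bound holds because $|v_-|\leq|v_+|$ there. For the second, we have $|v_+|^2\leq3(1+|v_-|^2)$. Thus either $|v_-|\leq1$ and $|v_+|^2\leq6$, or else $|v_+|\leq\sqrt6\,|v_-|$ and $|v_+|^2\leq|\phi|$.

By \eqref{onG} and \eqref{pointwise}, the energy of $v$ on $G\cap\{0<\omega<1\}$ is at most $C\kappa$. The coarea formula, Cauchy--Schwarz and Lemma \ref{lemma:bochner} then give
$$\int_0^1\Big(\int_{G\cap\{\omega=s\}}|\na v|\,d\mathcal H^1\Big)ds=\int_{G\cap\{0<\omega<1\}}|\na v||\na\omega|\leq C\kappa^{1/2}.$$
By Sard's theorem we can choose a regular value $s\in(0,1)$ of $\omega$ for which the bounded, smoothly bounded, possibly empty set $\Omega=\{\omega>s\}$ satisfies
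$$\ell:=\int_{G\cap\partial\Omega}|\na v|\,d\mathcal H^1\leq C\kappa^{1/2}.$$
Using \eqref{onG} and \eqref{pointwise} once more, we have
\begin{equation}\label{toJac}
\int\chi(v)|v_+|^2-\int_\Omega\chi(v)\Jac=\int_\Omega\chi(v)|v_-|^2+\int_{\R^2\setminus\Omega}\chi(v)|v_+|^2=O(\kappa).
\end{equation}

For almost every $p\in N$, let $\nu(p)\in\Z$ be the number of preimages of $p$ in $\Omega$, counted with the sign of $\Jac$. By the area formula, $\nu$ is integrable and $\int_\Omega h(v)\Jac=\int_Nh\nu$ for every continuous $h$. If $Y$ is a smooth vector field with compact support in $U$, then Stokes' theorem gives
$$\Big|\int_N\nu\Div Y\Big|=\Big|\int_{\partial\Omega}v^*(\iota_Y\mathrm{vol}_N)\Big|\leq\ell\,\norm Y_\infty.$$
So $\nu$ has total variation at most $\ell$ on $U$. The domain $U$ is smooth and connected, and the Sobolev--Poincar\'e inequality provides $c\in\R$ with $\norm{\nu-c}_{L^2(U)}\leq C\ell$. By compactness of $N$, the constant can be taken independent of $q$.

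Let $k$ be an integer nearest to $c$. Since $\nu$ takes integer values, $|\nu-k|\leq2|\nu-c|$ and
$$\int_U|\nu-k|\leq\int_U|\nu-k|^2\leq C\ell^2\leq C\kappa.$$
Therefore $\int_\Omega\chi(v)\Jac=\int_U\chi\nu=kA+O(\kappa)$. Combined with \eqref{toJac} and \eqref{reduced}, this gives $E(v)=(2k-\deg v)A+O(\kappa)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:bochner}]
Let $\na_1,\na_2$ be the covariant derivatives on $v^*TN$, and set $a=v_+$ and $h=1+|a|^2$. Since $J$ is parallel and $\na_1\partial_2v=\na_2\partial_1v$, we have
\begin{equation}\label{CR}
\na_1a+J\na_2a=\tfrac12\tau.
\end{equation}
Define $\eta_i=h^{-1}\ip{\na_ia,Ja}$ and $Z=h^{-1}\big(\ip{\tau,a},\ip{\tau,Ja}\big)$, and note that $|Z|\leq\frac12|\tau|$. From \eqref{CR} we get $\na\log h=2(\eta_2,-\eta_1)+Z$, and so
$$\Delta\log h=2\mu+\Div Z,\qquad\mu:=\partial_1\eta_2-\partial_2\eta_1.$$

To compute $\mu$, set $F=\ip{J\na_1a,\na_2a}$ and write $R^N$ for the curvature tensor of $N$. Then
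\begin{align*}
\partial_1\ip{\na_2a,Ja}-\partial_2\ip{\na_1a,Ja}&=\ip{R^N(\partial_1v,\partial_2v)a,Ja}+2F,\\
\partial_1h\,\ip{\na_2a,Ja}-\partial_2h\,\ip{\na_1a,Ja}&=2|a|^2F,
\end{align*}
which together give
$$\mu=h^{-1}\ip{R^N(\partial_1v,\partial_2v)a,Ja}+2h^{-2}F.$$
Squaring \eqref{CR} shows that $2F=|\na a|^2-\frac14|\tau|^2$. Hence $\mu\geq-C(e+|\tau|^2)$, and the negative part of $\mu$ has integral at most $C$. As $\eta$ has compact support, $\int\mu=0$, and thus $\norm\mu_1\leq C$.

The same computation applies to $v_-$, with $J$ replaced by $-J$. Subtracting, we find that
$$\Delta\omega=\tilde\mu+\Div\tilde Z,\qquad\norm{\tilde\mu}_1\leq C,\quad\norm{\tilde Z}_2\leq1.$$
Testing with the compactly supported Lipschitz function $\omega_1=\min(\max(\omega,0),1)$ gives $\norm{\na\omega_1}_2^2\leq C+\norm{\na\omega_1}_2$, which proves the lemma.
\end{proof}

We finish with the estimate for quadratic differentials.

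\begin{proof}[Proof of Lemma \ref{lemma:poincare}]
Since $\psi$ has compact support, the inhomogeneous Cauchy formula has no boundary term, and
$$|\psi(z)|\leq\frac1\pi\int_\C\frac{|\partial_{\bar z}\psi(\zeta)|}{|z-\zeta|}\,d^2\zeta.$$
We use the classical bound for the Cauchy kernel that is obtained by splitting the plane at $|z-\zeta|=R$. For every $\zeta$ and every $R>0$,
$$\int_\C\frac{m(z)}{|z-\zeta|}\,d^2z\leq2\pi R\norm m_\infty+R^{-1}\norm m_1.$$
The infimum of the right-hand side over $R$ is $2\sqrt{2\pi}\,\norm m_\infty^{1/2}\norm m_1^{1/2}$. The lemma follows from Fubini's theorem, since $2\sqrt{2\pi}\leq2\pi$.
\end{proof}

\end{document}
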